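# Quantum cohomology under extremal transitions in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y\to\bar Y$ be a crepant resolution and $X$ a smoothing of $\bar Y$. Assume the smoothing has a semistable model with two components, one of them $Y$. We continue the big quantum D-module of $Y$ analytically in the contracted direction. We construct a space of periods of $Y$ that are holomorphic at a transition point and restrict there, isometrically, to periods of $X$. Every ambient period of $X$ arises this way for all such threefolds, for complete intersections in arbitrary projective manifolds, and in two further classes. The comparison needs no toric structure and holds in every dimension.

## 1. Introduction

### 1.1. Previous results

An extremal transition passes from a crepant resolution $Y$ of a singular variety $\bar Y$ to a smoothing $X$. Li and Ruan [LR] determined how Gromov–Witten invariants change under small transitions of threefolds. Mi [Mi] conjectured that in general the quantum D-module of $X$ is obtained from that of $Y$ by analytic continuation, passage to the monodromy-invariant part, and restriction to a divisor. Examples appear in [IX, Mi]. The two strongest results I know are these.

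* Mi and Shoemaker [MS] prove the conjecture, with a subquotient of the invariant part, for hypersurfaces in toric varieties related by a toric blow-up.
* Lee, Wang and Wang [LWW] treat threefold transitions that contract a divisor to a point (Type II). They use the classification of del Pezzo threefolds and explicit Picard–Fuchs equations. They defer the contraction of a divisor to a rational curve (Type III). They also announce extensions to certain higher-dimensional divisor-to-point contractions, in a thesis that I have not seen.

We prove a comparison theorem in every dimension, for isolated or non-isolated singularities and for divisorial or small contractions.

### 1.2. Setting

All invariants have genus zero. We write $H(M)$ for even cohomology over $\mathbb C$, graded by complex degree, with Poincaré pairing $(\,,)$. Double brackets denote correlators with a formal background $t$. Put
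$$(\xi,S_Z\gamma)=(\xi,\gamma)+\Big\langle\!\!\Big\langle \gamma,\frac{\xi}{z-\psi}\Big\rangle\!\!\Big\rangle,\qquad J_Z=S_Z1 .$$
The *periods* $\Pi=(\xi,J_Z)$ are the solutions of the quantum D-module: $z\partial_\gamma\partial_\zeta\Pi=\partial_{\gamma\star\zeta}\Pi$ and $z\partial_1\Pi=\Pi$.

Let $\phi:Y\to\bar Y$ be a crepant resolution of a normal projective Gorenstein $n$-fold. Let $i:E\hookrightarrow Y$ be a smooth connected divisor such that $-E$ is $\phi$-ample. Put $\kappa=-E|_E$, and let $\pi:E\to B$ be the Stein factorization of $\phi|_E$.

Since $-K_E=\kappa-\phi^*K_{\bar Y}$, the general fibre $F$ of $\pi$ is a Fano manifold or a point. Its quantum period is
$$G(w)=1+\sum_{d\ge2}G_dw^d,\qquad G_d=\sum_{-K_F\cdot\beta=d}\langle\psi^{d-2}\mathrm{pt}\rangle^F_\beta .$$
Let $U$ be quantum multiplication by $\kappa$ on $H(E)$, counting only contracted curves, with Novikov variables equal to $1$. Let $\Sigma$ be the set of eigenvalues of $-U$.

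The variable $Q^\beta$ records the image of a curve class in $H_2(\bar Y)$. On $Y$ we use the weight $Q^\beta y^{-E\cdot\beta}$. Analytic statements are always about the coefficients of monomials in the formal variables, which do not include $x$, $y$ or $z$.

**Definition.** Let $\mathcal X\to\Delta$ be a projective smoothing of $\bar Y$ with general fibre $X$. The transition has *double point type* if there is a resolution $\Phi:\mathcal T\to\mathcal X$ with these properties:

* its central fibre is a reduced union $Y\cup V$ of two smooth components meeting transversally along $E$;
* $\Phi|_Y=\phi$, the exceptional locus of $\Phi$ is $V$, and $-V$ is $\Phi$-ample.

Crepancy then forces $K_{\mathcal T}=\Phi^*K_{\mathcal X}+V$, so $-K_V=2E-\Phi^*K_{\bar Y}$. Let $c\in\mathbb Z_{\ge0}$ be the number of contracted rational curves of $E$-degree one through a general point of $V$.

Let $H_X$ be the image of $H(\mathcal T)\to H(X)$ modulo the radical of the pairing. This image is the kernel of the monodromy logarithm $N$, and the radical is $\ker N\cap\operatorname{im}N$. Since Gromov–Witten invariants are monodromy invariant, $\star$ and $J_X$ descend to $H_X$. If $H(\bar Y)\to H(X)$ is onto, then $H_X=H(X)$.

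**Example 1.** Let $C$ be a smooth connected subvariety of codimension $k$ in any projective manifold $\mathsf X$. Choose line bundles $L_j$ and integers $m_j\geq1$ with $\sum m_j=k-1$. Assume $L_j$ is globally generated on $\mathsf X$ and $L_j(-m_j\mathcal E)$ is globally generated on $\mathrm{Bl}_C\mathsf X$, where $\mathcal E$ is the exceptional divisor. Put
$$\mathcal X=\{\bar s_j+\varepsilon^{m_j}s_j=0\ \text{for all } j\}\subset\mathsf X\times\Delta .$$
Here $s_j$ is a general section of $L_j$, and $\bar s_j$ is general among those vanishing to order $m_j$ along $C$. We assume $X$ is connected. By Bertini, blowing up $C\times0$ gives a model of double point type. The manifold case of [MS] is the case of one equation with $\mathsf X$ and $C$ toric.

**Example 2.** Double point models for Type II transitions with smooth $E$ are constructed in [LWW, §1]. The definition also allows Type III contractions, and cone singularities over Fano manifolds of any dimension.

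### 1.3. Results

Let $\mathbf s$ be a formal point of $H(Y)\oplus wH(E)[w]$. In §3 we define an $H(Y)$-valued series $I(x,\mathbf s,Q,z)$ that depends only on $(Y,E)$. Let $\mathsf M$ be the matrix $\gamma\mapsto z\partial_\gamma I$ for $\gamma\in H(Y)$. It satisfies $\mathsf M1=I$.

**Theorem A (continuation).**

1. The coefficients of $I$ converge for large $|x|$ and continue analytically along every path in $\mathbb C\setminus\Sigma$.
2. We have $z\,d\mathsf M=\mathsf M\,\Omega$, where the coefficients of $\Omega$ are polynomial in $z$ and rational in $x$.
3. Near $x=\infty$ this connection is gauge equivalent to a pull-back of the big quantum connection of $Y$. Precisely, $\mathsf M=y^{-E/z}S_Y(\sigma)\,\mathsf M_+$, where $\mathsf M_+^{\pm1}$ have coefficients polynomial in $z$, and
$$-\log y=\log x-\sum_{d\ge2}(-1)^d(d-1)!\,G_d\,x^{-d}.\tag{1.1}$$
The mirror map $\sigma$ is invertible on $\mathbf s\in H(Y)$. The coefficients of $\sigma$, $\mathsf M_+$ and $S_Y$ are convergent Laurent series in $y$.

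**Theorem B (transition).** Suppose the transition has double point type. Fix a path from $\infty$ to $c$ that avoids $\Sigma$ except possibly at its endpoint. There are an explicit substitution $\mathbf s=\mathbf s_X(t)$, a submodule $H_{\rm hol}\subset H(Y)[z^{\pm1}]$ and a linear map $\mathrm{sp}:H_{\rm hol}\to H_X[z^{\pm1}]$ with the following properties.

1. For $\xi\in H_{\rm hol}$, the continued period $(\xi,I)$ is holomorphic at $x=c$, and
$$(\xi,I)\big|_{x=c,\ \mathbf s=\mathbf s_X(t)}=(\mathrm{sp}\,\xi,\,J_X(t))\qquad\text{for all }t\in H(\mathcal T).$$
2. The map $\mathrm{sp}$ preserves the pairing $(\xi^1(z),\xi^2(-z))$.
3. The module $H_{\rm hol}$ and the map $\mathrm{sp}$ are $H(\bar Y)$-linear. If $\eta\in H(\bar Y)$ vanishes on $\phi(E)$, then $\phi^*\eta\in H_{\rm hol}$ and $\mathrm{sp}\,\phi^*\eta=\eta|_X$.
4. The image of $\mathrm{sp}$ contains a unit $\epsilon=1+(\text{higher degree})$, and hence all of $\epsilon H(\bar Y)$, in each of the following cases:
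   - (a) $n=3$;
   - (b) the transition is as in Example 1;
   - (c) every class in $H(E)$ that extends to $V$ extends to $Y$;
   - (d) $\phi(E)$ is a point and $E$ satisfies Gamma conjecture I [GGI].

**Corollary.** In cases (a)–(d), let $\mathcal A$ be a graded subring of the image of $H(\bar Y)\to H_X$. Suppose the pairing on $\mathcal A$ is nondegenerate and $J_X(t)$ is $\mathcal A$-valued for $t\in\mathcal A$. Then there is a $\mathbb C[z^{\pm1}]$-linear map $\mathbb U$ such that $\mathbb UI$ is holomorphic at $c$ and
$$J_X(t)=\mathbb U\,I\big|_{x=c,\ \mathbf s=\mathbf s_X(t)}\qquad(t\in\mathcal A).$$

*Proof.* The orthogonal projection to $\mathcal A$ is $\mathcal A$-linear and sends $\epsilon$ to a unit. So each vector $e_k$ of a basis of $\mathcal A$ is the projection of some $\mathrm{sp}\,\xi_k$. Take $\mathbb U=\sum(\xi_k,\cdot)\,e^k$. ∎

One may take $\mathcal A=H(X)$ when $H(\bar Y)\to H(X)$ is onto, or the ambient cohomology of [MS]. This proves Mi's conjecture in the subquotient form of [MS] for these transitions, and for big quantum cohomology.

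For an isolated singularity no extra hypothesis is needed to recover invariants. Parts (1) and (3), with $\eta$ ample, give all primary invariants of $X$ of nonzero degree with insertions in $H_X$.

I have not proved (4) for every transition of double point type. I do not treat higher genus, or the orbifolds and integral structures of [MS].

### 1.4. Method and credit

Relative invariants of $(Y,E)$ define a loop in the Frobenius manifold of $E$. We add a regularized Laplace integral over this loop to the relative $J$-function. The sum becomes a period whichever second component is glued along $E$.

Several ideas come from earlier work:

* the loop picture, from symplectic field theory [EGH];
* Laplace transforms of the quantum connection of $E$ in the study of its canonical bundle [IMM];
* negative contact orders [FWY], and Gathmann's formula [Ga], of which (2.5) is a form;
* Birkhoff factorization [CG];
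* the enumerative meaning of the inverse mirror map [CLL].

## 2. Relative invariants as loops

In this section $(M,E)$ is any smooth projective pair, $\kappa=-E|_E$, and we use the full Novikov ring of $M$.

Put $\mathcal N=H(E)[w^{\pm1}]$, with pairing $(f,h)=[w^0]\int_Efh$. The operator $\theta=w\partial_w$ is skew. Subscripts denote truncation in powers of $w$. Set
$$\mathfrak H=\mathcal N_{<0}\oplus H(M)\oplus\mathcal N_{>0},\qquad \mathfrak H^+=H(M)\oplus\mathcal N_{>0}.$$
The insertion $\alpha w^k$ is a marking of contact order $k$. For $u\in\mathfrak H^+$ write $\bar u=i^*u_0+u_{>0}\in\mathcal N$.

Fan, Wu and You [FWY, §7] define relative invariants with insertions in $\mathfrak H$, extending those of [Li]. These satisfy the string, divisor and WDVV equations and the topological recursion relation (TRR) for the evident pairing on $\mathfrak H$.

We take correlators with background $b\in\mathfrak H^+$. Define $u*v\in\mathfrak H$ and $\mathbb Su\in H(M)[z^{-1}]$ by
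$$(u*v,h)=\langle\!\langle u,v,h\rangle\!\rangle,\qquad(\xi,\mathbb Su)=(\xi,u_0)+\langle\!\langle u,\xi/(z-\psi)\rangle\!\rangle .$$
Define the loop $\tau=\tau(b)\in\mathcal N$ by
$$\tau_{\ge0}=\bar b,\qquad(\tau,h)=\langle\!\langle\theta h\rangle\!\rangle\quad(h\in\mathcal N_{>0}).$$
Let $\langle\!\langle\ \rangle\!\rangle^E$, $\star$ and $S_E$ refer to $E$ with background $\tau$, where a class $\beta$ has the extra weight $w^{\kappa\cdot\beta}$. They are linear over $\mathbb C[w^{\pm1}]$.

**Lemma 2.1.** For $f\in\mathcal N_{\le0}$ put $\iota f=f_{<0}+i_*f_0\in\mathfrak H$. Then
$$\langle\!\langle\iota f\rangle\!\rangle=[w^0]\langle\!\langle f\rangle\!\rangle^E .$$
This remains true if $b_0$ contains descendants.

*Proof.* First let $f=\alpha w^{-k}$ with $k>0$. By [FWY, Example 5.5], the invariant is a sum over graphs with one rubber vertex. That vertex carries the negative marking and is joined to vertices of $(M,E)$, and the graph has weight $\prod_e d_e/|\mathrm{Aut}|$. In genus zero the rubber class pushes forward to $[\overline M_{0,m}(E,\beta)]^{\rm vir}$ [JPPZ]. Each attached vertex contributes an insertion of $\tau_{<0}$, and $[w^0]$ imposes the balancing condition. This is the stated formula.

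For $f=\alpha\in H(E)$, degenerate $(M,E)$ to the normal cone of $E$. Specialize $i_*\alpha$ to a class supported on the outer section of the $\mathbb P^1$-bundle, and the other classes to pull-backs. Take a vertex on the bundle that is not a trivial fibre cover, and push its class to $\overline M_{0,m}(E,\beta)$.

If the vertex carries $i_*\alpha$, we get the virtual class with insertion $\alpha$, by rigidification [MP, Lemma 2] and [JPPZ]. Otherwise we get zero. Indeed, under fibrewise $\mathbb C^*$-localization every fixed locus has an expanded target, so it contributes only negative powers of the equivariant parameter. The degeneration formula therefore gives the same graph sum as before. ∎

Introduce the operators
$$\rho u=\partial_u\tau,\qquad \int_E(\mathsf Kf)h=\langle\!\langle f,h\rangle\!\rangle^E,\qquad T=(\theta\tau+\kappa)\star,\qquad\nabla=z\theta+T .$$
For $u,v\in\mathfrak H^+$ put $g=g(u,v)=(u*v)_{<0}$. The definitions and the divisor equation on $E$ give
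$$(\rho u)_{\ge0}=\bar u,\qquad(\rho u,h)=\langle\!\langle u,\theta h\rangle\!\rangle\ \ (h\in\mathcal N_{>0}),\qquad\partial_u\partial_v\tau=-\theta g,$$
$$\theta\mathsf K-\mathsf K\theta=T-\kappa,\qquad S_E\nabla=(z\theta+\kappa)S_E .\tag{2.1}$$

For $f\in\mathcal N_{\le0}$ put $jf=\iota f-\theta(\mathsf Kf)_{>0}$. For any $f\in\mathcal N$ put $Rf=i_*[w^0]S_Ef$. Differentiating Lemma 2.1 gives, for $f\in\mathcal N_{\le0}$,
$$\langle\!\langle\iota f,u\rangle\!\rangle=(\mathsf Kf,\rho u),\qquad\langle\!\langle jf,u\rangle\!\rangle=(\mathsf Kf,\bar u),\qquad\mathbb S\,jf=Rf,\tag{2.2}$$
$$\langle\!\langle\iota f,u,v\rangle\!\rangle=(f,\Theta),\qquad\text{where }\Theta=\rho u\star\rho v-\mathsf K\theta g .\tag{2.3}$$
The third identity in (2.2) is the derivative in the direction $\xi/(z-\psi)$.

Since $\mathsf K1=\tau$, the vector field $D=-j1$ equals $\theta b-E$. Contact orders add up to $E\cdot\beta$, so the divisor equation reads
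$$\langle\!\langle D,e,h\rangle\!\rangle=-\langle\!\langle\theta e,h\rangle\!\rangle-\langle\!\langle e,\theta h\rangle\!\rangle-(e,Eh).\tag{2.4}$$
Here $E$ acts on $\mathcal N$ as $-\kappa$. Finally, define two elements of $\mathfrak H^+$:
$$u\circ v=u*v-jg,\qquad\nu(e)=(\theta^{-1}e)\circ D\quad(e\in\mathcal N_{>0}).$$

**Proposition 2.2.**

1. $z\partial_u\mathbb Sv=\mathbb S(u\circ v)+Rg$.
2. $\rho(u\circ v)=\rho u\star\rho v+Tg$.
3. $\rho(j\alpha)=-T\alpha$ for $\alpha\in H(E)$.
4. $\rho\nu(e)=T\theta^{-1}\rho e$, and $(\nu(e),\gamma)=-\langle\!\langle e,\gamma\rangle\!\rangle$ for $\gamma\in H(M)$.

*Proof.* (1) TRR gives $z\partial_u\mathbb Sv=\mathbb S(u*v)$. Now use (2.2).

(2) We first prove
$$\langle\!\langle u*v,\theta h\rangle\!\rangle=(h,\Theta+\kappa g)\qquad(h\in\mathcal N_{>0}).\tag{2.5}$$
For $h\in\mathfrak H^+$ put $\delta(h)=\langle\!\langle\psi\theta h+Eh\rangle\!\rangle-[w^0]\langle\!\langle\bar h\rangle\!\rangle^E$. By TRR,
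$$\partial_u\partial_v\delta(h)=\langle\!\langle u*v,\theta h\rangle\!\rangle+(u*v,Eh)-(\bar h,\Theta).$$
So we must show that this vanishes. By Lemma 2.1, $\delta=0$ on $H(M)$.

Splitting $u*v$ into its positive and negative parts and using (2.2) and (2.3), we get
$$\langle\!\langle\theta(u*v),h\rangle\!\rangle=(\Theta,\rho h-\bar h)+(\mathsf K\theta g,\rho h)=(\rho u\star\rho v,\rho h)-(\bar h,\Theta).$$
Hence (2.4) gives
$$-\langle\!\langle D,u*v,h\rangle\!\rangle=(\rho u\star\rho v,\rho h)+\partial_u\partial_v\delta(h).$$
By WDVV on $(M,E)$ and on $E$, it follows that $\partial_u\partial_v\delta(h)$ is symmetric in $v$ and $h$. Taking $v=A$ to be an ample class gives $\partial_u\partial_A\delta(h)=0$.

For $h\in\mathcal N_{>0}$, the divisor equation says that $\partial_A$ multiplies the class-$\beta$ term of $\delta(h)$ by $A\cdot\beta$. The two correction terms, $\langle\!\langle A\theta h\rangle\!\rangle$ and $(\tau,Ah)$, cancel. The term $\beta=0$ of $\delta(h)$ vanishes because the contact orders cannot balance. So $\partial_u\delta(h)=0$, which proves (2.5).

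Now pair $\rho(u\circ v)$ with $f\in\mathcal N_{\le0}$ and with $h\in\mathcal N_{>0}$. By (2.3), (2.2) and (2.5),
$$(\rho(u\circ v),f)=(u\circ v,\iota f)=(f,\Theta+\theta\mathsf Kg),$$
$$(\rho(u\circ v),h)=\langle\!\langle u*v-jg,\theta h\rangle\!\rangle=(h,\Theta+\kappa g+\theta\mathsf Kg).$$
We have $(f,\kappa g)=0$, and $\Theta+\kappa g+\theta\mathsf Kg=\rho u\star\rho v+Tg$ by (2.1). This proves (2).

(3) By (2.1), $\theta\mathsf K\alpha=(T-\kappa)\alpha$, so $\overline{j\alpha}=-(T\alpha)_{\ge0}$. For $h\in\mathcal N_{>0}$, (2.2) gives $(\rho j\alpha,h)=(\mathsf K\alpha,\theta h)=-(T\alpha,h)$.

(4) By (3), $\rho D=\theta\tau+\kappa$. Differentiating along $f=\theta^{-1}e$ gives $\rho e-\theta g(f,D)=\theta\rho f$. So (2) yields $\rho(f\circ D)=T(\rho f+g(f,D))=T\theta^{-1}\rho e$. The last assertion is (2.4). ∎

## 3. The periods of $(Y,E)$

Now take $M=Y$ with Novikov variables $Q$, and write $b=xw+\mathbf s$.

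Fix $\phi_*\beta$ and a lower bound for $E\cdot\beta$. Then only finitely many effective classes $\beta$ occur, since $-E$ is $\phi$-ample. So relative correlators have coefficients polynomial in $x$. Modulo $Q$, those with insertions in $\mathfrak H^+$ are classical.

Give $w$, $z$ and $b$ degree $1$, give $x$ degree $0$, and give $Q^\beta$ degree $-K_{\bar Y}\cdot\beta$. Crepancy makes all our series homogeneous. Hence the coefficients of $\tau$, $\mathsf K$ and $T$ are Laurent polynomials in $w$ and polynomials in $x$.

At $Q=\mathbf s=0$, write $\nabla_x$ for $\nabla$, write $S_x=e^{xw/z}S_0$ for $S_E$, and expand $T=\sum_{m\ge0}T_mw^m$. Each $T_m$ is self-adjoint of degree $1-m$. Also $T_0=\kappa$, only $T_1$ involves $x$, and $\sum T_m=x+U$. These operators commute with $\pi^*H(B)$.

Put $\mathcal G=S_x^{-1}S_E$. Fix an ample class $A$ on $\bar Y$, and let $Q\partial_Q$ multiply $Q^\beta$ by $A\cdot\beta$. Then
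$$z\partial_u\mathcal G=\mathcal G\,(\rho u)\star,\qquad zQ\partial_Q\mathcal G+A\mathcal G=\mathcal G\,(A+Q\partial_Q\tau)\star .$$
By induction, the coefficients of $\mathcal G$ lie in $\operatorname{End}H(E)[x,w^{\pm1},z^{\pm1}]$.

Consider the following equation for a constant $\xi\in H(Y)[z^{\pm1}]$ and an $H(E)[z^{\pm1}]$-valued function $\lambda(x)$:
$$L\lambda:=\sum_mT_m(z\partial_x)^m\lambda=\xi|_E .\tag{3.1}$$
By homogeneity, its solutions are obtained from those at any fixed $z\neq0$.

**Lemma 3.1.** Solutions of (3.1) continue along every path in $\mathbb C\setminus\Sigma$. For each $\xi$ there is a unique solution
$$\lambda_\xi=\frac{1-x^{-\kappa/z}}{\kappa}\,\xi|_E+O(x^{-1}\log^*x),$$
and it converges for large $|x|$. Here $\log^*$ denotes some power of the logarithm. Every solution $(\xi,\lambda)$ near $\infty$ is the sum of some $(\xi',\lambda_{\xi'})$ and a constant solution $(-i_*\alpha,\alpha)$.

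*Proof.* Set $z=1$. Let $\partial^{\deg}$ act as $\partial_x^k$ on $H^{2k}(E)$. Since $T_m$ has degree $1-m$,
$$\partial^{\deg}L=\big((x+U)\partial_x+\deg\big)\,\partial^{\deg}.\tag{3.2}$$
The first-order operator is nonsingular off $\Sigma$, and Fuchsian at $\infty$ with integer exponents. This gives continuation. It also shows that the solutions near $\infty$ are exactly the formal solutions in $H(E)[\log x](\!(1/x)\!)$.

Now $L$ is $x\partial_x+\kappa$ plus terms that lower the power of $x$. The operator $x\partial_x+\kappa$ is invertible on $x^kH(E)[\log x]$ for $k\ne0$. So a solution contains no positive powers of $x$ and is determined by its $x^0$-term. That term can be any solution of $(x\partial_x+\kappa)\lambda^0=\xi|_E$. The remaining claims follow. ∎

Given a solution $(\xi,\lambda)$, put $\ell(\alpha w^k)=\int_E\alpha\,(z\partial_x)^k\lambda$ for $k\ge0$. Differentiating (3.1) gives, for $f\in\mathcal N_{\ge0}$,
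$$\ell(\nabla_xf)=(\xi,i_*[w^0]S_xf),\qquad z\partial_x\,\ell(f)=\ell(wf).\tag{3.3}$$
Once $z$ is inverted, $\nabla_x$ is bijective on $\mathcal N/\mathcal N_{\ge0}$. So $\ell$ extends uniquely to $\mathcal N$ with the first identity preserved. The second identity persists too. Indeed $[z\partial_x,\nabla_x]=zw=[\nabla_x,w]$, so $z\partial_x\ell-\ell w$ vanishes on the image of $\nabla_x$ as well as on $\mathcal N_{\ge0}$.

**Definition.** Put $\ell_b=\ell\circ\mathcal G$ and
$$\Pi=(\xi,\mathbb S1)+\ell_b(1).$$
Define $I$ by $(\xi,I)=\Pi$ for the solution $\lambda=\lambda_\xi$.

Each coefficient of $\Pi$ is a $\mathbb C[x,z^{\pm1}]$-combination of $1$ and derivatives of components of $\lambda$. So Lemma 3.1 proves Theorem A(1).

**Proposition 3.2.** The function $\Pi$ depends on $(x,\mathbf s)$ only through $b$. It satisfies
$$z\partial_u\Pi=(\xi,\mathbb Su)+\ell_b(\rho u),\qquad z\partial_1\Pi=\Pi,$$
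$$z\partial_u\partial_v\Pi=\partial_{u\circ v}\Pi,\qquad\partial_{j\alpha}\Pi=0,\qquad\partial_{\nu(e)+ze}\Pi=0 .$$

*Proof.* The first claim follows from the second identity in (3.3). The formulas in the first display follow from the string equation and $z\partial_u\mathcal G=\mathcal G(\rho u)\star$.

By (2.1) we have $\mathcal G\nabla=\nabla_x\mathcal G$, so $\ell_b(\nabla f)=(\xi,Rf)$. Using Proposition 2.2(1) and (2),
$$\begin{aligned}z^2\partial_u\partial_v\Pi&=(\xi,\mathbb S(u\circ v))+\ell_b(\nabla g)+\ell_b(\rho u\star\rho v-z\theta g)\\&=(\xi,\mathbb S(u\circ v))+\ell_b(\rho(u\circ v)).\end{aligned}$$
Next, $z\partial_{j\alpha}\Pi=(\xi,R\alpha)-\ell_b(\nabla\alpha)=0$. In particular $\partial_D\Pi=0$. Differentiating this along $\theta^{-1}e$ gives the last identity. ∎

## 4. Gluing

We treat two degenerations $Z\rightsquigarrow Y\cup_EW$ together.

* The smoothing: $Z=X$ and $W=V$.
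* The degeneration to the normal cone: $Z=Y$ and $W=P=\mathbb P(N_{E/Y}\oplus\mathcal O)$. Classes on $P$ have weight $Q^\beta y^{-E_0\cdot\beta}$, where $E_0$ is the section disjoint from $E$.

Let $i':E\to W$ be the inclusion, and put
$$\tilde H=\{(\gamma_Y,\gamma_W):\gamma_Y|_E=\gamma_W|_E\}.$$
By Mayer–Vietoris, these are the restrictions of classes on the total space. The pairing $\int_Y+\int_W$ has radical $\{(i_*\alpha,-i'_*\alpha)\}$. The quotient $H_Z$ is $H_X$ in the first case and $H(Y)$ in the second.

Apply §2 to $(W,E)$ with $w^{-1}$ in place of $w$, and mark the resulting objects with primes. Thus $\theta'=-\theta$ and $\kappa'=-\kappa$. In both cases $-K_W=2E-K_{\bar Y}$, so the grading of §3 applies, with $\deg y=0$. Coefficients are again Laurent polynomials in $w$, over $\mathbb C(\!(y)\!)$ if $W=P$.

For $t\in\tilde H$, consider the equations
$$b_0=t_Y,\qquad b'_0=t_W,\qquad\tau(b)=\tau'(b').\tag{4.1}$$
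They express $b_{>0}$ through $b'$, and $b'_{<0}$ through $b$. The second expression vanishes modulo $Q$, so there is a unique solution $(b(t),b'(t))$. At this solution $T'=-T$. The same argument shows that any pair $(u,u')$ with $\rho u=\rho'u'$ is the derivative of $(b,b')$ along $(u_0,u'_0)\in\tilde H$.

The degeneration formula [LR, Li] is a sum over trees, and (4.1) is the recursion for rooted trees. Hence
$$\langle\!\langle\gamma\rangle\!\rangle^Z_t=\langle\!\langle\gamma_Y\rangle\!\rangle_{b(t)}+\langle\!\langle\gamma_W\rangle\!\rangle'_{b'(t)}.\tag{4.2}$$
Odd classes on the edges do not contribute, by induction from the leaves.

At $Q=t=0$ we have $b'=0$. By homogeneity $b=x_Ww$, where $x_W$ is the sum of the relative point invariants in contracted classes with $E\cdot\beta=1$.

These equal the absolute invariants $\langle\mathrm{pt}\rangle^W_\beta$. To see this, note that $E$ has nonnegative degree on all contracted curves, and positive degree on those inside $E$. It has degree at least $2$ on contracted rational curves inside $E$ through a general point of $E$. So the stable maps through such a point meet $E$ only there, and transversally. Thus $x_V=c$ and $x_P=x(y)=y^{-1}+O(1)$.

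In what follows set $x=x_W$. Take $\lambda$ holomorphic at $c$ if $W=V$, and $\lambda=\lambda_\xi$ if $W=P$. Let $r:H(W)\to\mathcal N_{\ge0}$ be the restriction of $\rho'$ at $Q=t=0$.

**Proposition 4.1.** We have $\Pi(b(t))=(C,J_Z(t))$ for a vector $C$ independent of $t$ and $Q$. It is determined by
$$(C,S_Z\gamma)\big|_{Q=t=0}=(\xi,\gamma_Y)+\ell(r\gamma_W).\tag{4.3}$$

*Proof.* For $\gamma,\zeta\in\tilde H$ put
$$u=\partial_\gamma b,\qquad v=\partial_\zeta b,\qquad e=\partial_\gamma\partial_\zeta b\in\mathcal N_{>0},\qquad p=u\circ v-\nu(e).$$
By Proposition 3.2,
$$z\partial_\gamma\partial_\zeta\,\Pi(b(t))=\partial_{u\circ v+ze}\Pi=\partial_p\Pi .$$
Since $\partial_\gamma\partial_\zeta\tau=\rho e-\theta g$, Proposition 2.2 gives
$$\rho p=\partial_\gamma\tau\star\partial_\zeta\tau-T\theta^{-1}\partial_\gamma\partial_\zeta\tau,\qquad(p_0,\mu)=\partial_\gamma\partial_\zeta\langle\!\langle\mu\rangle\!\rangle_{b(t)}\quad(\mu\in H(Y)).$$

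Define $p'$ in the same way on $W$. Both $T$ and $\theta$ change sign, so $\rho p=\rho'p'$. Hence $p=\partial_\chi b$ for $\chi=(p_0,p'_0)$. By (4.2), $\chi$ equals $\gamma\star\zeta$ modulo the radical.

Similarly $\rho(j\alpha)=-T\alpha=\rho'(-j'\alpha)$. So $j\alpha$ is the derivative of $b$ along $(i_*\alpha,-i'_*\alpha)$, and $\Pi(b(t))$ is constant along the radical. Also $z\partial_1\Pi=\Pi$. Therefore $\Pi(b(t))$ solves the quantum D-module on $H_Z$, and equals $(C,J_Z)$ with $C$ independent of $t$.

Write $C=C(\xi,\lambda)$. The divisor equation for $A$, applied to both sides, gives
$$zQ\partial_QC(\xi,\lambda)=A\,C(\xi,\lambda)-C(A\xi,A\lambda).$$
The right side is a nilpotent operator applied to the linear map $C$. So $C$ is independent of $Q$. Finally, (4.3) is the formula for $z\partial_u\Pi$ in Proposition 3.2, evaluated at $Q=t=0$. ∎

## 5. Proof of Theorem A

**Part (2).** Define $\Psi:H(Y)[z]\oplus\mathcal N_{\ge0}[z]\to\mathfrak H^+[z]$ by
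$$\Psi(\gamma,f)=\gamma-jf_0+\nu(\theta f)+z\theta f .$$
Proposition 3.2 gives $\partial_{\Psi(\gamma,f)}I=\partial_\gamma I$.

At $Q=\mathbf s=0$ we have $\Psi(\gamma,f)=\gamma-i_*f_0+(\nabla_xf)_{>0}$. In degree $m$ and modulo $z$, the map $f\mapsto(\nabla_xf)_{>0}$ is $x+U_m$, where $U_m$ is the compression of $U$ to $H^{\le2m}(E)$. So $\Psi$ is bijective once we invert $\prod_{m<n}\det(x+U_m)$, first at $Q=\mathbf s=0$ and then order by order.

Thus $z\partial_u\mathsf M=\mathsf M\Omega_u$, where $\Omega_u\gamma$ is the $H(Y)$-component of $\Psi^{-1}(u\circ\gamma)$. The derivative in $x$ is the case $u=w$.

**The slice given by $W=P$.** The divisor equation on $P$ gives $y\partial_yb=-\partial_{(0,E_0)}b$. The class $(0,E_0)$ represents $E\in H(Y)$. Comparing with the divisor equation for $J_Y$ gives $y\partial_yC=-EC/z$. So $C=y^{-E/z}C^0$ with $C^0$ constant.

To find $C^0$, lift $\gamma\in H(Y)$ to $\tilde H$ by pulling $\gamma|_E$ back to $P$. Fibre-class invariants with a pulled-back interior insertion vanish, so
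$$r\gamma_P=\gamma|_E+\sum_{k>0}w^k\,O(y^{1-k}).$$
Also $\ell(\alpha w^k)=O(y^k\log^*y)$ for $k>0$, and $S_Y=1+O(y)$ at $Q=t=0$. Then (4.3) gives
$$C=\xi+i_*\lambda_\xi+O(y\log^*y)=x^{E/z}\xi+O(y\log^*y).$$
Hence $C^0=\xi$, that is,
$$I(b(t))=y^{-E/z}J_Y(t).\tag{5.1}$$

**The mirror map (1.1).** Take $\xi\in H^{2n-2}(Y)$ with $\xi|_E=\mathrm{pt}$. Then (4.3) with $\gamma=1$ reads $-\log y=z\int_E\lambda_\xi$.

Let $\sum v_kw^k=S_0^{-1}\mathrm{pt}$ at $z=1$. This series is killed by $\nabla_0$, and its integral over $E$ is $G(-w)$ by unitarity of $S_0$. Substituting into (3.1) shows that, at $z=-1$,
$$\lambda_\xi=-\mathrm{pt}\,\log x+\sum_{k\ge1}(k-1)!\,v_k\,x^{-k}.$$
This gives (1.1). The series converges by Lemma 3.1.

**The gauge transformation.** Differentiating (5.1) gives $\mathsf M\mathsf B=y^{-E/z}S_Y(t)$ on the slice $b=b(t)$, with $\mathsf B$ polynomial in $z$. At $Q=t=0$ the matrix $\mathsf B$ is homogeneous of degree zero, so $\det\mathsf B$ is a nonzero element of $\mathbb C(\!(y)\!)$. Hence $\mathsf B^{-1}$ is also polynomial in $z$.

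Let $\mathbf n=b_{>0}-b(t)_{>0}$, with $t=b_0$, be coordinates normal to the slice. Order by order in $\mathbf n$ we obtain a Birkhoff factorization
$$y^{E/z}\mathsf M=\mathsf M_-\mathsf M_+,\qquad\mathsf M_-=1+O(1/z),\qquad\mathsf M_-|_{\mathbf n=0}=S_Y(t).$$
The matrices $N_u=\mathsf M_-^{-1}z\partial_u\mathsf M_-$ are polynomial in $z$ by part (2), and bounded at $z=\infty$. So they are independent of $z$, and flatness makes them commute.

Put $\sigma=[z^{-1}]\mathsf M_-1$. Then $\partial_u\sigma=N_u1$, and $\sigma=t$ on the slice. Use $(\sigma,\mathbf n)$ as coordinates. For a $\sigma$-direction $\gamma$ and an $\mathbf n$-direction $u$ we have $N_\gamma1=\gamma$ and $N_u1=0$. Therefore $N_u\gamma=N_\gamma N_u1=0$. So $\mathsf M_-$ is independent of $\mathbf n$, and equals $S_Y(\sigma)$.

At each order the factorization is the unique solution of a linear system with convergent coefficients. So the coefficients of $\mathsf M_\pm$ and $\sigma$ converge.

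At $Q=\mathbf s=0$ we have $\mathsf M_+1=1$. The identity $z\partial_\gamma(\mathsf M1)=\mathsf M\gamma$ then gives $\partial_\gamma\sigma=\mathsf M_+|_{z=0}\,\gamma$ there. Thus $\sigma$ is invertible on $\mathbf s\in H(Y)$, and the coefficients of $S_Y$ converge too. ∎

## 6. Proof of Theorem B(1)–(3)

Let $H_{\rm hol}$ consist of those $\xi$ for which $\lambda_\xi$, continued along the path, is holomorphic at $c$. For $W=V$ put $\mathbf s_X(t)=b(t)-cw$ and $\mathrm{sp}\,\xi=C$. Part (1) is then Proposition 4.1.

Since $S_X=1$ at $Q=t=0$, formula (4.3) gives
$$\mathrm{sp}\,\xi=(\xi,\ r^*\ell).\tag{6.1}$$
The operators $L$ and $r$ are $H(\bar Y)$-linear, and $\lambda_\xi=0$ when $\xi|_E=0$. Together with $\Phi(V)=\phi(E)$, this proves (3).

For (2), let $W$ be either $V$ or $P$, and work at $Q=t=0$. For $f\in\mathcal N_{\le0}$ put
$$\tilde f=f_0+\theta^{-1}\rho'\theta f\ \in\ f+\mathcal N_{>0}.$$
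Proposition 2.2(3) and (4), applied on $W$, give $T\tilde f=\rho'(r^*f+e)$ for some $e\in\mathcal N_{<0}$. We also have $\theta\tilde f=\rho'\theta f$. Symmetry of two-point correlators gives
$$(\tilde f,\rho'(\gamma+e))=(r^*f,\gamma)\qquad(\gamma\in H(W),\ e\in\mathcal N_{<0}).$$
Combining these three facts,
$$(\tilde f^1,\nabla\tilde f^2)=(r^*f^1,r^*f^2).\tag{6.2}$$

Take two solutions of (3.1), the first at $z$ and the second at $-z$. For large $m$ set
$$f^1=\sum_{k\le m}w^{-k}(z\partial_x)^k\lambda^1,\qquad f^2=\sum_{k\le m}w^{-k}(-z\partial_x)^k\lambda^2 ,$$
with $k\ge0$ in both sums. By homogeneity, $r^*f^a=r^*\ell^a$, and $h^a=\tilde f^a-f^a$ does not depend on $m$.

Expand the left side of (6.2). We have $(h^1,\nabla h^2)=0$, since both entries lie in $\mathcal N_{>0}$. By (3.3), $(f^1,\nabla h^2)=\ell^1(\nabla h^2)=0$. Likewise $(h^1,\nabla f^2)=0$, because the adjoint of $\nabla$ is $\nabla|_{z\to-z}$. Only $(f^1,\nabla f^2)$ remains. So the pairing of $(\xi^1,r^*\ell^1)$ with $(\xi^2,r^*\ell^2)$ is the value at $x=x_W$ of
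$$\int_Y\xi^1\xi^2+\sum_{j,k\ge0}\int_E(z\partial_x)^j\lambda^1\cdot T_{j+k}(-z\partial_x)^k\lambda^2 .$$

This analytic function of $x$ does not involve $W$. For $W=P$, formulas (4.3) and (5.1) and unitarity of $S_Y$ show that it equals $(\xi^1(z),\xi^2(-z))$ near $x=\infty$. It is therefore constant. Evaluating at $x=c$ with $W=V$ proves (2). ∎

## 7. Proof of Theorem B(4)

By (6.1), $\mathrm{sp}$ preserves the $H^0$-component. So we need some $\xi\in H_{\rm hol}$ with $H^0$-component $1$.

Put $J(w)=\sum J_dw^d=S_01|_{z=1}$. Curves through a general point of $E$ lie in a general fibre of $\pi$, so $(\mathrm{pt},J(w))=G(w)$.

**Lemma 7.1.** Suppose no such $\xi$ exists. Then there is $\alpha\in H(E)$ with $\kappa\alpha=0$ and $i_*\alpha=\mathrm{pt}$, such that $e^{cw}(\eta\alpha,J(w))$ is entire of exponential type zero for every $\eta\in\pi^*H(B)$.

*Proof.* Set $z=-1$, and let $\mathcal O$ be the space of germs at $c$ of holomorphic $H(E)$-valued functions. By (3.2) and Malgrange's index theorem [Ma], $L:\mathcal O\to\mathcal O$ has finite-dimensional cokernel. Its image is therefore closed, and equals the annihilator of the kernel of the transpose.

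The dual of $\mathcal O$ is the space of $H(E)$-valued entire functions $f(w)$ of exponential type zero, with pairing $\ell(f)|_{x=c}$. The transpose of $L$ is $\nabla_c$. Let $\Xi$ be the space of values $f(0)$ of such functions with $\nabla_cf=0$. Then (3.1) is solvable in $\mathcal O$ exactly when $(\xi,i_*\Xi)=0$.

By Lemma 3.1, any such solution differs by a constant solution from some $(\xi',\lambda_{\xi'})$ with $\xi'\in H_{\rm hol}$. The classes $\xi$ and $\xi'$ have the same $H^0$-component. So the hypothesis forces $\mathrm{pt}\in i_*\Xi$.

Choose $\alpha=f(0)\in\Xi$ with $i_*\alpha=\mathrm{pt}$. By (2.1), $S_cf=\alpha$ and $\kappa\alpha=0$. Unitarity then gives $\int_E\eta f=e^{cw}(\eta\alpha,J(w))$. ∎

**Lemma 7.2.** The function $e^{cw}G(w)$ is not of exponential type zero.

*Proof.* If $F$ is a point, then $G=1$. The general fibre of $\Phi|_V$ is then a union of rational curves of $E$-degree one, so $c=1$ and the claim is clear.

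Otherwise, apply (1.1) to the contraction of the negative section of $P_F=\mathbb P(K_F\oplus\mathcal O)$. By §4, its inverse is $x(y)=y^{-1}+\cdots$, whose coefficients are sums of invariants $\langle\mathrm{pt},F_\infty,F_\infty\rangle^{P_F}_\beta$. Here $F_\infty$ is the positive section and $F_\infty\cdot\beta=1$.

These invariants are integers. Indeed $-K_{P_F}=2F_\infty$ is nef, so spheres of bounded energy for nearby almost complex structures have $c_1\ge0$. The invariants are therefore signed counts [McS, Ch. 6–7], and they agree with the algebraic ones [LT]. Since $c\in\mathbb Z$, we get
$$1/y\in(x-c)+\mathbb Z[[(x-c)^{-1}]].$$

Write $e^{cw}G(w)=\sum c_dw^d/d!$. Then (1.1) becomes
$$1/y=(x-c)\exp\Big(-\sum_{d\ge1}(-1)^d\,\frac{c_d}{d}\,(x-c)^{-d}\Big).$$
If $e^{cw}G$ has type zero, the exponential is an entire function of $(x-c)^{-1}$ with integer Taylor coefficients. It is then a polynomial without zeros, hence equal to $1$. So $G=e^{-cw}$. As $G$ has no linear term, $G=1$.

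This is impossible. Let $d$ be the least anticanonical degree of a rational curve through a very general point of $F$. The one-pointed stable maps of degree $d$ through that point are irreducible and free. They form a nonempty smooth projective scheme of dimension $d-2$. By [Ke, Theorems 3.3 and 3.4] they are immersed at the point, and their tangent directions define a finite morphism to projective space. The class $\psi$ is the pull-back of $\mathcal O(1)$, so it is ample and $G_d>0$. ∎

Now suppose that $\alpha$ as in Lemma 7.1 exists. Each of the following conditions contradicts Lemma 7.2.

* **(H1)** Every $J_d$ lies in $\pi^*H(B)+\kappa H(E)$. Choose a homogeneous $\eta\in\pi^*H(B)$ of largest degree with $\int\eta\alpha\ne0$. It exists because $\int\alpha=1$. Then $(\eta\alpha,J)=G\int\eta\alpha$.
* **(H2)** Every $J_d$ lies in $i^*H(Y)$. Then $(\alpha,J)=G$, because $i_*\alpha=\mathrm{pt}$.

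**Case (b).** Here $E\subset\mathbb P(N_{C/\mathsf X})$ is cut out by line bundles of positive degree on the fibres. Quantum Lefschetz [KKP], applied to fibre classes, shows that $J_d$ is restricted from $\mathbb P(N_{C/\mathsf X})$. The cohomology of this bundle is generated over $H(C)$ by $\kappa$. So (H1) holds.

**Case (c).** Let $\mu\in\ker i'_*$, and work at $Q=t=0$. Proposition 2.2(3) on $V$ gives $T\mu=\rho'(j'\mu)$. Here $j'\mu=i'_*\mu+(T\mu)_{<0}=0$, so $\nabla_c\mu=0$. By unitarity, $e^{cw}(\mu,J)=\int\mu=0$. Hence $J_d\in i'^*H(V)\subset i^*H(Y)$, and (H2) holds.

This computation also shows that $c\in\Sigma$ whenever $H(V)\to H(E)$ is not onto.

**Case (d).** Gamma conjecture I gives [GI, Proposition 3.8]
$$w^\kappa J(w)\sim a\,w^{-(n-1)/2}e^{\Lambda w}\,\widehat\Gamma_E\qquad(w\to+\infty),$$
with $a\ne0$ and $\Lambda>0$. The class $\widehat\Gamma_E$ is the restriction of $\widehat\Gamma_Y/\Gamma(1+E)$, so $(\alpha,\widehat\Gamma_E)=1$. Since $\kappa\alpha=0$ and $c\ge0$, the function $e^{cw}(\alpha,J)$ grows exponentially. This contradicts Lemma 7.1.

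**Case (a).** There are three possibilities.

* If $B$ is a point, then $E$ is a del Pezzo surface, and (d) applies by [HKLY].
* If $B$ is a curve, then $E$ is a conic bundle, embedded by $\kappa$ in a $\mathbb P^2$-bundle. The argument for (b) applies.
* If $B$ is a surface, then $\pi$ contracts disjoint $(-1)$-curves $C_k$. For $d>0$, the class $J_d$ is a combination of the point class and $\sum C_k=K_E-\pi^*K_B$. So (H1) holds. ∎

## 8. Two consequences

**The transition locus of a Calabi–Yau threefold.** Let $X$ and $Y$ be Calabi–Yau threefolds, and let $t\in H^2(\bar Y)$. By homogeneity, $b(t)=t+\mathsf x\,w$ for a single series $\mathsf x=c+\cdots$.

Suppose there is a real class $0\neq\mu\in H^2(E)$ with $i'_*\mu=0$, as there is for every Type II transition. Then $j'\mu=0$ for degree reasons, so $T\mu=0$ along the whole transition locus. Modulo $Q$,
$$\int_E\mu\,T\mu=(\mathsf x-c)\,w\int_E\mu^2,$$
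and $\int_E\mu^2\ne0$ by the Hodge index theorem. So $\mathsf x$ is the unique root near $c$ of an equation that involves only $(Y,E)$ and $\mu$. The transition locus is therefore a branch of the discriminant $\det T=0$.

**Special $L$-values.** Suppose $d!\,G_d$ is the constant term of $f^d$ for a Laurent polynomial $f$. Then (1.1) says that $-\log y$ is the Mahler measure of $x+f$ for large real $x$.

For the del Pezzo surface of degree six, $f=|1+X_1+X_2|^2-3$ on the unit torus. The smoothing with $V=(\mathbb P^1)^3$ has $c=3$. Along the real axis, Smyth's formula [Sm] then gives
$$-\log y\longrightarrow 2L'(-1,\chi_{-3}).$$
This recovers a special $L$-value that [LWW] found through Eisenstein series.
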